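# Large deviations for the Euclidean random matching problem in dimension $d\ge 3$

Claude

*Autonomous unpublished manuscript*

**Abstract:** Two independent samples of $n$ uniform points in a cube of $\mathbb R^d$, $d\ge3$, are matched so as to minimize the sum of the $p$-th powers of the distances, with $p\ge1$. The normalized mean cost is known to converge to a constant $\beta$. We determine the logarithmic asymptotics of both tails of the cost, for every $d\ge3$ and every $p\ge1$. Deviations below $\beta$ have speed $n$. Deviations above $\beta$ have speed $n^{1-2/d}$ up to the Sobolev exponent $p=2d/(d-2)$, and speed $n^{d/(d+p)}$ beyond it. Their rate function is given by a variational problem, which is explicit for $p=2$. The same results hold for the Wasserstein distance between one sample and the Lebesgue measure. The proof adapts the method of streams that Dembin and Théret used for maximal flows in first passage percolation.

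## 1 Introduction

### 1.1 First definitions and main results

#### 1.1.1 Plans, samples and the optimal cost

We fix $d\ge3$ and $p\in[1,\infty)$. We write $m$ for the Lebesgue measure, $m_B$ for its restriction to $B$, $|B|=m(B)$ and $Q=[0,1]^d$. Densities are identified with measures. A *plan* from $\lambda$ to $\lambda'$ is a measure $\gamma$ on $\mathbb R^d\times\mathbb R^d$ with marginals $\gamma^1=\lambda$ and $\gamma^2=\lambda'$. Its *edges* are the segments $[x,y]$ with $(x,y)\in\operatorname{supp}\gamma$. For $z\in\mathbb R^d$ we set
$$W_z(\lambda,\lambda')=\min_\gamma\int|y-x+z|^p\,d\gamma(x,y),\qquad W=W_0,\qquad \mathsf d=W^{1/p}.$$

Let $L=n^{1/d}$ and $\Lambda=[0,L]^d$. Let $\mu=\sum_{i\le n}\delta_{X_i}$, where the $X_i$ are independent and uniform in $\Lambda$. We treat two models together, indexed by the number $b$ of samples.

- If $b=2$, then $\nu=\sum_{i\le n}\delta_{Y_i}$ is an independent copy of $\mu$.
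- If $b=1$, then $\nu=m_\Lambda$.

We study
$$Z_n=\frac1nW(\mu,\nu).$$
For $b=2$, this is the matching cost $\frac1n\min_\pi\sum_i|X_i-Y_{\pi(i)}|^p$. In both cases it equals $n^{p/d}$ times the $p$-th power of the $p$-Wasserstein distance between the corresponding probability measures on $Q$. All the objects below depend on $d$, $p$ and $b$.

#### 1.1.2 The limiting objects and the main results

The first object is the cost per unit volume of a matching that carries a prescribed mean current $z$.

**Theorem 1.1 (Elementary cost function).** *For every $z\in\mathbb R^d$, the variable $W_z(\mu,\nu)/n$ converges in $L^1$ to a constant $\Phi(z)$. The function $\Phi$ is even and convex, and $\Phi^{1/p}$ is $1$-Lipschitz. With $\beta=\Phi(0)$, we have $\Phi(z)\ge\max(\beta,|z|^p)$. If $p=2$, then $\Phi(z)=\beta+|z|^2$.*

A *stream* in a cube is a vector field or a vector measure carried by that cube. Its divergence is taken in the sense of distributions on $\mathbb R^d$, so an equation $\operatorname{div}\sigma=\rho$ includes the absence of flux through the boundary. For $\rho\in L^2(Q)$ with zero mean, set
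$$\mathcal E(\rho)=\inf\Big\{\int_Q\Phi(\sigma)\,dm:\ \sigma\in L^p(Q,\mathbb R^d),\ \operatorname{div}\sigma=\rho\Big\}.$$

The second object describes localized defects. Write $\operatorname{ent}(u)=u\log u-u+1$ and $H(f)=\int\operatorname{ent}(f)\,dm$, the integral being taken over the domain of $f$. A *bubble* is a pair $(f,f')$ of non-negative functions on $[0,\infty)^d$, equal to $1$ outside a bounded set, such that
$$\int(f-1)=\int(f'-1)=0,\qquad 0<H(f)+H(f')<\infty.$$
If $b=1$, we also require $f'=1$. For large $R$, the quantity $T_R(f,f')=W(f1_{[0,R]^d},f'1_{[0,R]^d})$ is non-increasing in $R$. We call $T(f,f')$ its limit and set
$$A=\sup_{(f,f')}\frac{T(f,f')}{(H(f)+H(f'))^{1+p/d}},\qquad p^*=\frac{2d}{d-2},\qquad v_n=\min\big(n^{1-2/d},\,n^{d/(d+p)}\big).$$
We shall see that $0<A<\infty$ when $p\ge p^*$. Note that $v_n=n^{1-2/d}$ exactly when $p\le p^*$.

A pair $(\rho,h)$, with $\rho\in L^2(Q)$ of zero mean and $h\ge0$, is *admissible* if $h=0$ when $p<p^*$, and $\rho=0$ when $p>p^*$. With the convention $A\cdot0=0$, define
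$$J(x)=\inf\Big\{\frac1{2b}\int_Q\rho^2\,dm+h:\ (\rho,h)\text{ admissible},\ \mathcal E(\rho)+Ah^{1+p/d}\ge x\Big\}.$$

**Theorem 1.2 (Upper large deviations).** *On $(\beta,\infty)$, the function $J$ is finite, positive, continuous and strictly increasing. For every $x>\beta$,*
$$\lim_{n\to\infty}\frac1{v_n}\log\mathbb P(Z_n\ge x)=-J(x).$$
*In particular,*
$$J(x)=\frac{\pi^2}{2b}(x-\beta)\quad\text{if }p=2,\qquad J(x)=\Big(\frac{x-\beta}{A}\Big)^{d/(d+p)}\quad\text{if }p>p^*.$$

Let $\beta_{\min}$ be the infimum of $Z_n$ over all $n$ and all positions of the points. It vanishes when $b=2$.

**Theorem 1.3 (Lower large deviations).** *We have $\beta_{\min}<\beta$. For every $x>\beta_{\min}$, the limit*
$$I(x)=-\lim_{n\to\infty}\frac1n\log\mathbb P(Z_n\le x)$$
*exists and is finite. The function $I$ is convex, and $I(x)>0$ if and only if $x<\beta$.*

**Remark 1.4.** For $p<p^*$, an excess of cost comes from a density fluctuation of size $n^{-1/d}$ spread over the whole cube. For $p>p^*$, it comes from one bubble in a corner. At $p=p^*$ the two mechanisms have the same speed. By the Borel–Cantelli lemma, the two theorems also give $Z_n\to\beta$ almost surely for all $p\ge1$.

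### 1.2 Background

#### 1.2.1 Notation and streams

The letters $C,c$ denote positive constants, which depend only on $d$ and $p$ unless stated otherwise. Cubes have sides parallel to the axes, and the dyadic cubes of $Q$ are closed. Let $B$ be a cube, and let $t$ divide its side length. We use the following notation.

- $\lambda^B=|B|\,\lambda|_B/\lambda(B)$ is the normalized restriction of $\lambda$. It is $m_B$ if $\lambda(B)=0$.
- $\zeta_t$ is the density obtained by averaging a signed measure $\zeta$ on each cube $D$ of the partition of $B$ into cubes of side $t$.
- $\operatorname{loc}_t(\lambda)=\sum_DW(\lambda|_D,\lambda_t|_D)$. It is at least $W(\lambda,\lambda_t)$.
- $\mathsf d_\varepsilon(\lambda,\lambda')=\mathsf d(\lambda+\varepsilon m_B,\lambda'+\varepsilon m_B)$ for $\varepsilon\in(0,1]$.
- $\|\zeta\|_{-1}$ is the infimum of $\|j\|_p$ over the streams $j$ in $B$ whose divergence is $\zeta$ minus its mean on $B$.

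To a plan $\gamma$ we attach a stream and a cost measure:
$$j_\gamma=\int\!\!\int_0^1(y-x)\,\delta_{x+\tau(y-x)}\,d\tau\,d\gamma,\qquad c_\gamma=\int\!\!\int_0^1|y-x|^p\,\delta_{x+\tau(y-x)}\,d\tau\,d\gamma.$$
We have $\operatorname{div}j_\gamma=\gamma^1-\gamma^2$. The *$\ell$-rescaling* of a measure is $\ell^{-d}$ times its image under $x\mapsto x/\ell$.

#### 1.2.2 Classical tools

The function $W_z$ is subadditive and positively homogeneous in $(\lambda,\lambda')$. In particular, adding the same measure to $\lambda$ and $\lambda'$ does not increase $W$. The function $\mathsf d$ is a distance, and $W_z^{1/p}$ is $1$-Lipschitz for $\mathsf d$ in each argument. If $\lambda_t=\lambda'_t$, then
$$W(\lambda,\lambda')\le Ct^p|\lambda-\lambda'|(B).\tag{1.1}$$
If $\operatorname{div}j=\lambda-\lambda'$, and if $\lambda,\lambda'\ge\varepsilon m$ on a set outside which $j$ vanishes, then
$$\mathsf d(\lambda,\lambda')\le\varepsilon^{-1}\|j\|_p.\tag{1.2}$$
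For $p>1$, this follows from the Benamou–Brenier inequality [2, Theorem 8.3.1] applied to the linear interpolation. For $p=1$, it follows from Kantorovich duality.

We use four probabilistic inequalities. Here $\mathcal H$ is the relative entropy.

- (Rosenthal [24].) For independent centred $\xi_i$ and $q\ge2$, we have $\mathbb E|\sum\xi_i|^q\le C_q\big((\sum\mathbb E|\xi_i|^2)^{q/2}+\sum\mathbb E|\xi_i|^q\big)$.
- (Freedman [17].) A martingale started at $0$, with increments bounded by $1$ and predictable variation $V$, satisfies $\mathbb P(|M_n|\ge u,\,V_n\le v)\le2\exp(-u^2/(2u+2v))$.
- (Marton [23].) If $\mathbb P$ is a product law on $N$ coordinates, any law $\mathbb Q$ can be coupled with $\mathbb P$ so that the mean number of differing coordinates is at most $\sqrt{N\mathcal H(\mathbb Q|\mathbb P)/2}$.
- For every event $E$,
$$-\mathbb Q(E)\log\mathbb P(E)\le\mathcal H(\mathbb Q|\mathbb P)+\log2.\tag{1.3}$$

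We often pass from random to deterministic sequences as follows. If countably many sequences of random variables converge in probability to constants, a diagonal argument gives events of probability tending to $1$ such that all these convergences hold along every sequence of outcomes chosen in these events.

### 1.3 State of the art

#### 1.3.1 The typical cost

The study of random matchings goes back to Ajtai, Komlós and Tusnády [1]. For $d\ge3$, the constant $\beta$ was obtained in [12, 8] for $p=1$, in [5, 11] for $p<d/2$, and by Goldman and Trevisan [20] for all $p\ge1$. Its dependence on the boundary conditions is studied in [21]. In the plane there is a logarithmic correction, and the constants were found in [3] for $p=2$ and in [4] for all $p$.

#### 1.3.2 Deviations of the cost

Deviations much larger than the typical cost are understood. Sanov's theorem covers those of order $n^{p/d}$. For $p=1$, intermediate orders are treated in [18, 6]. In these regimes the microscopic structure of the matching plays no role.

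At the scale of the typical cost, the results we know are inequalities. They include those of Fournier and Guillin [16], and the polynomial tail bounds of D'Achille, Mattesini and Trevisan [9] for $p<d^2/2$. Fluctuations of the quadratic cost on the torus are studied in [14]. Seppäläinen and Yukich [25] proved large deviation principles for nearly additive functionals, such as the length of the travelling salesman tour. The two-sample cost is not nearly additive, because an imbalance between the samples must be carried over long distances. To our knowledge, the existence of a rate function for the upper tail of $Z_n$ was open for every $d\ge3$ and every $p$.

#### 1.3.3 Streams in first passage percolation

Dembin and Théret [10] obtained the upper large deviations of the maximal flow in a domain by working with streams. They attach an elementary function to a constant stream in a cube. A mixing lemma reconnects streams whose fluxes agree on a mesoscopic scale. From it they deduce that the elementary function exists, that it is convex, and that its integral governs a general stream.

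We follow this scheme. Here the elementary function is a cost and not a rate. The corridors of high capacity in [10] are replaced by a small fraction of the mass, spread uniformly. Nothing bounds the flux, and this is why bubbles appear.

Several other ideas are borrowed. The comparison of transport costs with negative Sobolev norms and the subadditive construction of Section 3 follow [3, 20]. Effective costs depending on a mean current appear in the homogenization of transport on graphs [19]. Section 4 combines De Giorgi's cut-off with the blow-up method of [15]. Section 5 uses conditional densities as in [13], and separates atoms of entropy as in [22].

### 1.4 Sketch of the proof

An event of probability $e^{-O(v_n)}$ changes few points. The sample therefore looks typical on small scales, and its coarse density has entropy $O(v_n)$. This entropy produces a macroscopic imbalance $\rho$ and some atoms.

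To bound the cost from above, we choose a stream $\sigma$ with divergence $\rho$. On each small macroscopic cube we use an optimal plan whose mean current is close to $\sigma$, and we reconnect these plans by mixing. Around each atom we use the definition of $A$.

To bound the cost from below, we cut a cube out of an optimal plan and complete it, again by mixing, into a competitor for $\Phi$.

**Organization of the paper.** Section 2 contains the deterministic lemmas. Theorem 1.1 is proved in Section 3, and the lower bound on the cost in Section 4. Theorems 1.2 and 1.3 are proved in Sections 5 and 6.

## 2 Technical lemmas

In this section $B$ is a cube of side $\ell$, the scale $t$ divides $\ell$, and $\varepsilon\in(0,1]$.

### 2.1 Mixing

**Lemma 2.1.** *There is a kernel $K$ on $B\times B$, with $|K(x,y)|\le C|x-y|^{1-d}$, such that for $\zeta\in L^1(B)$ the divergence of $K\zeta=\int K(\cdot,y)\zeta(y)\,dy$ is $\zeta$ minus its mean. Moreover:*

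1. *$\|\zeta\|_{-1}\le C\ell\|\zeta\|_p$ and $\|\zeta-\zeta_t\|_{-1}\le Ct\|\zeta-\zeta_t\|_p$.*
2. *$\|\zeta\|_{-1}\le C\|\zeta\|_{dp/(d+p)}$ if $p\ge p^*$, and $\|\zeta\|_{-1}\le C\ell^{1-d/2+d/p}\|\zeta\|_2$ if $p\le p^*$.*
3. *If $p>1$, weak convergence in $L^p(B)$ implies convergence for $\|\cdot\|_{-1}$.*

*Proof.* Let $K(\cdot,y)$ be the stream of the plan $\delta_y\otimes m_B/|B|$, which is Bogovskii's kernel:
$$K(x,y)=\frac{x-y}{|B|}\int_0^11_B\Big(y+\frac{x-y}\tau\Big)\tau^{-d-1}\,d\tau.$$
The integrand vanishes for $\tau<|x-y|/(\sqrt d\,\ell)$, which gives the bound on $K$. Item 1 is Young's inequality, applied in $B$ and in each cube of side $t$. Item 2 is the Hardy–Littlewood–Sobolev inequality, followed by Hölder's inequality when $p<p^*$. Item 3 holds because a weakly singular kernel defines a compact operator on $L^p(B)$. ∎

**Lemma 2.2 (Mixing).** *Let $\lambda,\lambda'$ be measures on $B$ with the same mass.*

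1. *If $\lambda,\lambda'\ge\varepsilon m_B$, then*
$$\mathsf d(\lambda,\lambda')\le Ct\,|\lambda-\lambda'|(B)^{1/p}+\varepsilon^{-1}\|\lambda_t-\lambda'_t\|_{-1}.$$
2. *If $\omega$ has the same mass as $\lambda$, then*
$$W_z(\lambda,\lambda')^{1/p}\le W_z(\lambda+\varepsilon\omega,\lambda'+\varepsilon\omega)^{1/p}+\varepsilon^{1/p}\big(\mathsf d(\lambda,\omega)+\mathsf d(\lambda',\omega)\big).$$
*In particular, if this mass is $|B|$ and $\varepsilon\le2^{-p}$, then*
$$\mathsf d(\lambda,\lambda')\le2\mathsf d_\varepsilon(\lambda,\lambda')+4\varepsilon^{1/p}\mathsf d(\lambda',m_B).\tag{2.1}$$
3. *If $0\le\omega\le2m_B$, then $\mathsf d_\varepsilon(\lambda,\lambda')\le3\varepsilon^{-1}\mathsf d(\lambda+\omega,\lambda'+\omega)$.*
4. *Any two measures $\alpha,\alpha'$ on $B$ satisfy $\operatorname{loc}_t(\alpha)\le C\operatorname{loc}_t(\alpha')+Ct^p|\alpha-\alpha'|(B)$.*

*Proof.* 1. Let $\zeta=\lambda-\lambda'$. Removing the common measure $\lambda\wedge\lambda'-\varepsilon m_B$ gives $\mathsf d(\lambda,\lambda')\le\mathsf d_\varepsilon(\zeta^+,\zeta^-)$. Replace $\zeta^\pm$ by $(\zeta^\pm)_t$ using (1.1), and then apply (1.2).

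2\. We have $W_z(\lambda,\lambda')\le W_z(\lambda+\varepsilon\lambda,\lambda'+\varepsilon\lambda')$ and $\mathsf d(\lambda+\varepsilon\lambda,\lambda+\varepsilon\omega)\le\varepsilon^{1/p}\mathsf d(\lambda,\omega)$. For (2.1), use also $\mathsf d(\lambda,m_B)\le\mathsf d(\lambda,\lambda')+\mathsf d(\lambda',m_B)$.

3\. Let $k=\lceil2/\varepsilon\rceil$, and consider the measures $(1-i/k)\lambda+(i/k)\lambda'+\varepsilon m_B$ for $0\le i\le k$. Two consecutive ones are obtained by adding a common measure to $(\lambda+\omega)/k$ and $(\lambda'+\omega)/k$. The triangle inequality concludes.

4\. Let $D$ be a cube of side $t$ and $\Delta=|\alpha-\alpha'|(D)$. If $\alpha'(D)=0$, use (1.1). Otherwise set $a=\alpha(D)/\alpha'(D)$. Moving $\alpha|_D$ to $a\alpha'|_D$ costs at most $Ct^p\Delta$. Moving the latter to its average costs $aW(\alpha'|_D,\alpha'_t|_D)\le W(\alpha'|_D,\alpha'_t|_D)+Ct^p\Delta$. ∎

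**Lemma 2.3 (Completion of a plan).** *Let $\lambda,\lambda'$ have mass $|B|$ on $B$. Let $\gamma$ be a measure on $B\times B$ such that $\alpha=\lambda-\gamma^1$ and $\alpha'=\lambda'-\gamma^2$ are non-negative. Then*
$$\begin{aligned}W_z(\lambda,\lambda')^{1/p}\le{}&\Big(\int|y-x+z|^pd\gamma\Big)^{1/p}+\operatorname{loc}_t(\alpha)^{1/p}+\operatorname{loc}_t(\alpha')^{1/p}+\varepsilon^{-1}\|\alpha_t-\alpha'_t\|_{-1}\\&+|z|\big(\alpha(B)+\varepsilon|B|\big)^{1/p}+\varepsilon^{1/p}\big(\mathsf d(\lambda,m_B)+\mathsf d(\lambda',m_B)\big).\end{aligned}$$

*Proof.* Apply Lemma 2.2(2) with $\omega=m_B$. Transport $\gamma^1$ by $\gamma$, and transport $\alpha+\varepsilon m_B$ by a plan that is optimal for $\mathsf d_\varepsilon(\alpha,\alpha')$. Minkowski's inequality produces the term in $|z|$. To bound $\mathsf d_\varepsilon(\alpha,\alpha')$, pass through $\alpha_t$ and $\alpha'_t$ and use (1.2). ∎

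### 2.2 Entropy and bubbles

**Lemma 2.4.** *If $f\ge0$ has mean $1$ on $B$, then*
$$W(f,m_B)\le CH(f)^{1+p/d}+C\,1_{p<p^*}\,\ell^{d+p-dp/2}H(f)^{p/2}.$$

*Proof.* We may assume $H=H(f)>0$. Write $f-1=\zeta'+\zeta''$, where $\zeta'=(f-1)1_{|f-1|\le1/4}$. Then $\|\zeta'\|_2^2+\|\zeta''\|_1\le C_1H$. If $4C_1H\ge\ell^d$, the trivial bound $C\ell^{d+p}$ suffices.

Otherwise choose $t$ with $4C_1H\le t^d\le2^{d+2}C_1H$, and put $\zeta=\zeta'+(\zeta'')_t$. We have $|\zeta|\le1/2$ and $\|\zeta\|_2^2\le CH$. By (1.1), $W(f,1+\zeta)\le Ct^pH\le CH^{1+p/d}$. By (1.2), $\mathsf d(1+\zeta,m_B)\le2\|\zeta\|_{-1}$. We conclude with Lemma 2.1(2). When $p\ge p^*$, we use that $q=dp/(d+p)\ge2$, so that $\|\zeta\|_q^q\le CH$. ∎

The next lemma is a form of the $L^\infty$ estimate of [7].

**Lemma 2.5.** *Let $p>1$. There is $c>0$ with the following property. Let $w$ lie on an edge of an optimal plan, at distance at least $\tau$ from both ends. Then every edge starting within distance $c\tau$ of $w$ is longer than $c\tau$.*

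*Proof.* Choose $c$ such that $(1+2c)^p2^{1-p}<1-2c$. Let the edge be $[x,y]$, of length $R$, and let $\tau'\in[\tau,R/2]$ be the distance from $w$ to the nearer end. Suppose that $[x',y']$ is an edge with $|x'-w|\le c\tau$ and $|y'-x'|\le c\tau$. Cyclical monotonicity gives
$$R^p\le|x-y'|^p+|x'-y|^p\le((1+2c)\tau')^p+(R-(1-2c)\tau')^p.$$
The right side is at most $(1+2c)^p\tau'(R/2)^{p-1}+R^{p-1}(R-(1-2c)\tau')<R^p$, a contradiction. ∎

**Lemma 2.6.** *Let $\gamma$ be a plan between two densities $f,f'$ on $[0,R]^d$, whose edges have length at most $u/2$, where $4u\le R$. Assume that $f=f'=1$ on $\Sigma=[0,4u]^d\setminus[0,u]^d$, and that $f,f'$ have the same integral on $[0,u]^d$. Then*
$$T_{4u}(f,f')^{1/p}\le\Big(\int_{x\in[0,4u]^d}|y-x|^pd\gamma\Big)^{1/p}+C\Big(\int_{x\in\Sigma}|y-x|^pd\gamma\Big)^{1/p}.$$

*Proof.* Let $\theta(x)=\min(1,(3-|x|_\infty/u)_+)$. Add to $\theta(x)\gamma$ the identity plan of $(1-\theta)m_{[0,4u]^d}$. On $[0,4u]^d$, the result is a plan from $f$ to $f'+e$, where
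$$e(dy)=\int(\theta(x)-\theta(y))\,\gamma(dx,dy).$$
Only edges with both ends in $\Sigma$ contribute to $e$. Hence $e$ is a density on $\Sigma$, with $|e|\le1/2$, $\int e=0$ and $\|e\|_p^p\le u^{-p}\int_{x\in\Sigma}|y-x|^pd\gamma$.

The segments from $\Sigma$ to $[3u,4u]^d$ stay in $\Sigma$. The construction of Lemma 2.1, with this cube as target, gives a stream in $\Sigma$ with divergence $e$ and norm at most $Cu\|e\|_p$. We conclude by (1.2). ∎

**Corollary 2.7.** *Let $p\ge p^*$. Then $0<A<\infty$. For every $\varepsilon>0$ there is an integer $R_\varepsilon$ such that $T_{R_\varepsilon}(f,f')\le(1+\varepsilon)T(f,f')$ for all bubbles that equal $(1,1)$ outside $Q$ and satisfy $H(f)+H(f')\le1$.*

*Proof.* Lemma 2.4 gives $A<\infty$. If $f'=1$ and $f$ vanishes on a cube, then $T(f,f')>0$. Thus $A>0$.

Take a bubble as in the statement and an optimal plan for $T_R(f,f')$. Its cost is at most $C$. An edge of length $10\tau$, with $\tau\ge\sqrt d$, contains a point at distance at least $\tau$ from its ends and from $Q$. Lemma 2.5 then gives $\tau^{d+p}\le C$. So all edges are shorter than a constant $C_2\ge1$.

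The shells $\Sigma$ associated with $u=2C_24^i$, $0\le i<N$, are disjoint. One of them carries at most a fraction $1/N$ of the cost. For large $R$, Lemma 2.6 yields
$$T_{2C_24^N}(f,f')^{1/p}\le(1+CN^{-1/p})\,T_R(f,f')^{1/p}.$$
Let $R\to\infty$ and choose $N$ large. ∎

## 3 Construction and convexity of the elementary cost function

A *normalized sample of size $N$* in $B$ is $|B|/N$ times the sum of the Dirac masses at $N$ independent uniform points of $B$.

### 3.1 A preliminary lemma

**Lemma 3.1.** *Let $\lambda$ be a normalized sample of size $N$ in $B$. Then $\mathbb EW(\lambda,m_B)\le C|B|(|B|/N)^{p/d}$. If $|B|/2\le N\le2|B|$, $t\ge1$ and $w$ is a deterministic function with $|w|\le1$, then*
$$\mathbb E\|(w\lambda-wm_B)_t\|_{-1}^p\le Ct^{-p(d-2)/2}|B|.$$

*Proof.* The average of $K(x,\cdot)$ on the cube of side $t$ containing $y$ is bounded by $C(t+|x-y|)^{1-d}$. So the value at $x$ of $K(w\lambda-wm_B)_t$ is a sum of $N$ independent centred vectors, whose $q$-th moments add up to at most $Ct^{d-(d-1)q}$ for each $q\ge2$. Here we use $d\ge3$. Rosenthal's inequality with $q=\max(p,2)$ gives the second bound.

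For the first bound, we may assume $N=|B|$ by scaling. Take $t\in[1,2]$ and combine (1.1), (1.2), (2.1) and the second bound. ∎

### 3.2 Existence

**Proposition 3.2.** *There is a function $\Phi$ with the following property. Let $|B|\to\infty$, and let $\lambda,\lambda'$ be independent normalized samples in $B$ of sizes $N,N'\sim|B|$, with $\lambda'=m_B$ instead if $b=1$. Then $F=W_z(\lambda,\lambda')/|B|$ converges to $\Phi(z)$ in $L^1$.*

*Proof.* Let $\phi_N(z)$ be the value of $\mathbb EF$ when $N=N'=|B|$, and set $\Phi(z)=\liminf_N\phi_N(z)$. The functions $\phi_N^{1/p}$ are $1$-Lipschitz. They are bounded at $0$ by Lemma 3.1. In this proof the constants may depend on $z$.

**Step 1. Lower bound on the mean.** A normalized sample of size $N+1$ is the average of its normalized subsamples of size $N$. Since $W_z$ is convex, $\mathbb EF$ is non-increasing in $N$ and in $N'$. For $N=N'$, scaling gives
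$$\mathbb EF=u^p\phi_N(z/u),\qquad u=(|B|/N)^{1/d}.\tag{3.1}$$
Comparing with the size $\max(N,N')$, we get $\liminf\mathbb EF\ge\Phi(z)$.

**Step 2. Paving $B$ with smaller cubes.** Fix $\eta,\varepsilon\in(0,1)$, and then a large $N_0$ with $\phi_{N_0}(z)\le\Phi(z)+\eta$. Divide $B$ into cubes $D$ of side $t$, where $(1+\eta)N_0\le t^d\le(1+2\eta)N_0$. Put $a_D=\lambda(D)/|D|$ and $a'_D=\lambda'(D)/|D|$. Let $w_D=\min(a_D,a'_D,1)$ if $D$ contains at least $N_0$ points of each sample, and $w_D=0$ otherwise. Let $\gamma=\sum_Dw_D\gamma_D$, where $\gamma_D$ is optimal for $W_z(\lambda^D,\lambda'^D)$.

Given the numbers of points in the cubes, the costs of the $\gamma_D$ are independent and bounded in terms of $N_0$ and $z$. By monotonicity and (3.1), the conditional mean of $|B|^{-1}\int|y-x+z|^pd\gamma$ is at most $\Phi(z)+C\eta$. Its conditional variance tends to $0$ as $|B|\to\infty$.

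**Step 3. Reconnecting the cubes.** We apply Lemma 2.3. Here $\alpha=\sum_D(a_D-w_D)\lambda^D$ and $\alpha_t-\alpha'_t=\lambda_t-\lambda'_t$. By Lemma 3.1, the conditional mean of $W(\lambda^D,m_D)$ is at most $C|D|$ when $a_D\ge1/2$. In all cases it is at most $Ct^p|D|$, and $\mathbb P(a_D<1/2)\le e^{-ct^d}$. Also $\mathbb E(a_D-w_D)\to0$ when $|B|\to\infty$ and then $N_0\to\infty$.

In this double limit, the means of
$$\alpha(B),\qquad\operatorname{loc}_t(\alpha),\qquad\operatorname{loc}_t(\alpha'),\qquad\|\lambda_t-\lambda'_t\|_{-1}^p$$
are therefore $o(|B|)$, the last one by Lemma 3.1. Letting $\varepsilon,\eta\to0$, we obtain $\mathbb E(F-\Phi(z))_+\to0$. Together with Step 1, this proves the convergence in $L^1$. ∎

Conditioning on the numbers of points and translating the second sample gives the form in which we use this result. If $|B|\to\infty$ and $B,B+z\subset\Lambda$, then
$$W(\mu^B,\nu^{B+z})/|B|\longrightarrow\Phi(z)\quad\text{in probability}.\tag{3.2}$$

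### 3.3 Convexity

For $\ell\ge1$, let $t(\ell)$ be the number of the form $2^{-i}\ell$ that lies in $[\ell^{1/(p+2)},2\ell^{1/(p+2)})$. Thus $t(\ell)\to\infty$ and $t(\ell)^{p+1}=o(\ell)$.

**Lemma 3.3.** *Fix $z$ and let $t=t(L)$. Let $B$ be a deterministic cube with side of order $L$, such that $B,B+z\subset\Lambda$. Set $\zeta=\nu^B-\nu^{B+z}$. There are streams $j$ in $\Lambda$ with $\operatorname{div}j=\zeta_t$ such that, in probability,*
$$\|j-z1_B\|_p=o(n^{1/p}),\qquad t^p|\zeta|(\Lambda)=o(n).$$

*Proof.* Let $B'$ be $B$ or $B+z$. In probability, $\nu(B')/|B'|=1+O(n^{-1/2})=1+o(1/L)$. Hence $|\zeta|(\Lambda)=O(L^{d-1})$, which gives the second claim.

Lemma 3.1 with $w=1_{B'}$ and Lemma 2.1(1) give $\|(\nu^{B'})_t-(1_{B'})_t\|_{-1}=o(n^{1/p})$. Moreover
$$\|(1_{B'})_t-1_{B'}\|_{-1}\le Ct(tL^{d-1})^{1/p}=o(n^{1/p}).$$
Finally, $1_B-1_{B+z}$ is the divergence of $z\int_0^11_{B+\tau z}\,d\tau$. This stream differs from $z1_B$ by $o(n^{1/p})$ in $L^p$. ∎

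*Proof of Theorem 1.1.* The convergence and the Lipschitz property come from Proposition 3.2. The symmetry of the cube shows that $\Phi$ is even. The mean displacement $n^{-1}\int(y-x)\,d\gamma$ is the same for all plans from $\mu$ to $\nu$, and its expectation is zero. This gives $\Phi(z)\ge|z|^p$ by Jensen's inequality, and $\Phi(z)=\beta+|z|^2$ for $p=2$.

Let $z=\vartheta z_1+(1-\vartheta)z_2$ with $\vartheta\in[0,1]$. Take $B=[R,L-R]^d$, where $R=|z_1|+|z_2|$, and put $\bar\nu=\vartheta\nu^{B+z_1}+(1-\vartheta)\nu^{B+z_2}$. By subadditivity and (3.2),
$$W(\mu^B,\bar\nu)\le\big(\vartheta\Phi(z_1)+(1-\vartheta)\Phi(z_2)+o(1)\big)n$$
in probability. The streams that Lemma 3.3 provides for $z_1$, $z_2$ and $z$ cancel up to $o(n^{1/p})$ in the combination $\bar\nu-\nu^{B+z}$.

Let $\omega=|B|m_\Lambda/n$. Lemma 2.2(1) gives $\mathsf d(\bar\nu+\varepsilon\omega,\nu^{B+z}+\varepsilon\omega)=o(n^{1/p})$ for each $\varepsilon$. Both $\bar\nu$ and $\nu^{B+z}$ are at distance $O(n^{1/p})$ from $\omega$. Indeed, Lemma 3.1 applies in each translate of $B$, and the homothety from that translate onto $\Lambda$ moves points by a bounded amount. By Lemma 2.2(2), $\mathsf d(\bar\nu,\nu^{B+z})=o(n^{1/p})$.

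Thus $\Phi(z)\le\vartheta\Phi(z_1)+(1-\vartheta)\Phi(z_2)$. An even convex function is minimal at $0$, so $\Phi\ge\beta$. ∎

## 4 The cost of a macroscopic stream

### 4.1 Regular sequences

Let $S$ be a dyadic cube of side $\delta$, and let $\kappa\in\{1/4,1/8,\dots\}$. We fix a smooth function $\theta_{S,\kappa}$ with values in $[0,1]$ and compact support in the interior of $S$. We require that it equals $1$ at the points of $S$ at distance at least $\kappa\delta$ from $\partial S$, and that $|\nabla\theta_{S,\kappa}|\le C/(\kappa\delta)$.

Let $\ell\to\infty$ and $B=\ell S$. A sequence of measures $\lambda$ of mass $|B|$ on $B$ is *typical at scale* $t=2^{-i(\ell)}\ell$ if:

- **(T1)** $1/2\le\lambda_t\le2$ for large $\ell$.
- **(T2)** For each dyadic $S'\subset S$, we have $\operatorname{loc}_t(\lambda|_{\ell S'})\le C_0|\ell S'|$ for large $\ell$.
- **(T3)** $\|(w\lambda-wm_B)_t\|_{-1}=o(\ell^{d/p})$ for $w=1$ and for each $w=\theta_{S,\kappa}(\cdot/\ell)$.

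Here $C_0$ is one plus the value of $\beta$ for $b=1$. By (1.2), these properties imply $\mathsf d(\lambda_t,m_B)=o(\ell^{d/p})$ and $W(\lambda,m_B)\le C|B|$.

Normalized samples of size $\sim|B|$ satisfy (T1)–(T3) in probability whenever $\ell^c\le t\le\ell^{1-c}$ for some $c>0$. Indeed, Chernoff's bound shows that $\lambda_t\to1$ uniformly. Then (T2) follows from Proposition 3.2, with $b=1$, in the cubes of side $t$, conditionally on their numbers of points. Property (T3) follows from Lemma 3.1.

Let $O\subset(0,1)^d$ be open. A sequence of pairs $(\mu,\nu)$ indexed by $\ell\to\infty$ is *regular in $O$* if there is $M$ such that the following holds for all dyadic $S\subset O$ and all $z\in\mathbb Q^d$. Let $B=\ell S$, let $\lambda=\mu^B$, and let $\lambda'$ be the translate of $\nu^{B+z}$ by $-z$. Then:

- $\mu(B)/|B|$ and $\nu(B+z)/|B|$ are within $M/\ell$ of $1$ for large $\ell$.
- $W_z(\lambda,\lambda')/|B|\to\Phi(z)$.
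- $\lambda$ and $\lambda'$ are typical at scale $t(\ell)$.

In particular, the $\ell$-rescalings of $\mu$ and $\nu$ converge vaguely to $m$ in $O$.

### 4.2 The lower bound

**Proposition 4.1.** *Let $(\mu,\nu)$ be regular in $O$. For each $\ell$, let $\gamma$ be an optimal plan between two measures that agree with $\mu$ and $\nu$ on $\ell O$. Assume that $\ell^{-d}c_\gamma(\ell O)$ is bounded. Along a subsequence, the $\ell$-rescalings of $j_\gamma$ and $c_\gamma$ converge vaguely in $O$. Any such limits $\sigma$ and $\mathfrak c$ satisfy*
$$\frac{d\mathfrak c}{dm}\ge\Phi\Big(\frac{d\sigma}{dm}\Big)\quad\text{a.e. in }O.$$

*Proof.* In Steps 1 to 3 we assume $p>1$.

**Step 1. The edges are short.** Let $E\subset O$ be compact. Suppose that, for a fixed small $\tau$ and infinitely many $\ell$, an edge of length at least $2\tau\ell$ meets $\ell E$. By Lemma 2.5, there is a ball of radius $c\tau\ell$, well inside $\ell O$, in which only edges longer than $c\tau\ell$ start. Its $\mu$-mass is of order $\ell^d$. So $c_\gamma(\ell O)$ is at least of order $\ell^{d+p}$, a contradiction.

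The edges meeting $\ell E$ thus have length $o(\ell)$. By Hölder's inequality, the rescaled streams are locally bounded and their limit points belong to $L^p_{\rm loc}(O)$.

**Step 2. Cutting out a cube.** Fix $S\subset O$ of side $\delta$, a vector $z\in\mathbb Q^d$, and $\kappa$. Write $t=t(\ell)$ and $\theta=\theta_{S,\kappa}(\cdot/\ell)$. Let $\tilde\gamma$ be the image of $\gamma$ under $(x,y)\mapsto(x,y-z)$. Set
$$\gamma'=a\,\theta(x)\tilde\gamma,\qquad a=\frac{|B|}{\max(\mu(B),\nu(B+z))}.$$
By Step 1, for large $\ell$ the marginals of $\gamma'$ are dominated by $\lambda$ and $\lambda'$, and $\int|y-x+z|^pd\gamma'\le a\,c_\gamma(B)$. The remainders of Lemma 2.3 are
$$\alpha=(1-a_1\theta)\lambda,\qquad\alpha'=(1-a_2\theta)\lambda'-ae,\qquad e(dy)=\int(\theta(x)-\theta(y))\,\tilde\gamma(dx,dy),$$
where $a,a_1,a_2$ are within $CM/\ell$ of $1$.

The edges that contribute to $e$ lie in $B$, and $|\nabla\theta|=O(1/\ell)$. Hölder's inequality in each cube of side $t$, with (T1), gives
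$$|e|(B)=O(\ell^{d-1}),\qquad\|e_t\|_p=O(\ell^{d/p-1}).$$
So the functions $\ell e_t(\ell\,\cdot)$ are bounded in $L^p(S)$. Testing against a smooth function and using Step 1, we find that their weak limit is $-\nabla\theta_{S,\kappa}\cdot(\sigma-z)$. By items 3 and 1 of Lemma 2.1,
$$\limsup\ell^{-d/p}\|e_t\|_{-1}\le C\kappa^{-1}\|\sigma-z\|_{L^p(S)}.$$

**Step 3. Completing the plan.** By (T3) and Lemma 2.1(1),
$$\|\alpha_t-\alpha'_t\|_{-1}\le a\|e_t\|_{-1}+CM\delta|B|^{1/p}+o(\ell^{d/p}).$$
In total variation, $\alpha$ is within $O(t\ell^{d-1})$ of $(1-\theta_t)\lambda$, and $\alpha'$ is within $O(t\ell^{d-1})$ of $(1-\theta_t)\lambda'$. The weight $1-\theta_t$ is constant on the cubes of side $t$. It vanishes outside a layer of volume $C\kappa|B|$. By Lemma 2.2(4), (T1), (T2) and $t^{p+1}=o(\ell)$, we get
$$\alpha(B)+\operatorname{loc}_t(\alpha)+\operatorname{loc}_t(\alpha')\le C\kappa|B|$$
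for large $\ell$. Lemma 2.3 now gives
$$\Phi(z)^{1/p}\le\Big(\frac{\mathfrak c(S)}{|S|}\Big)^{1/p}+C(1+|z|)(\varepsilon+\kappa)^{1/p}+\frac C\varepsilon\Big(M\delta+\frac{\|\sigma-z\|_{L^p(S)}}{\kappa|S|^{1/p}}\Big).$$
Let $S$ shrink to a Lebesgue point $x$ of $\sigma$ and $\mathfrak c$. Then let $z\to\sigma(x)$, and finally let $\varepsilon,\kappa\to0$. This proves the result for $p>1$.

**Step 4. The case $p=1$.** Edges may now be long, so we cut the stream and not the plan. Compactness follows from $|j_\gamma|\le c_\gamma$. Keep the notation of Step 2. By duality, $W_z(\lambda,\lambda')$ is the supremum of $\int\varphi\,d(\mu^B-\nu^{B+z})$ over smooth $1$-Lipschitz functions $\varphi$ with zero mean on $B$. Such a function is bounded by $C\delta\ell$ on $B\cup(B+z)$.

Split $\mu^B$ with the weight $\theta$, and split $\nu^{B+z}$ with the weight $\theta(\cdot-z)$. The outer parts contribute
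$$\int\varphi(1-\theta)\,d\lambda-\int\varphi(\cdot+z)(1-\theta)\,d\lambda'\le C(1+|z|)\kappa|B|+o(\ell^d).$$
For this bound, replace $\varphi(\cdot+z)$ by $\varphi$, average both measures at scale $t$ as in Step 3, and use (T3). Up to an error $CM\delta|B|+o(\ell^d)$, the inner parts contribute
$$\int\varphi\theta\,d(\mu-\nu)+\int\varphi\,\nabla\theta\cdot z\,d\nu\le c_\gamma(B)-\int\varphi\,\nabla\theta\cdot d(j_\gamma-z\nu).$$
The functions $\varphi(\ell\,\cdot)/\ell$ form a relatively compact subset of $C(S)$, so we may pass to the limit uniformly in $\varphi$. We obtain
$$\Phi(z)\le\frac{\mathfrak c(S)}{|S|}+C(1+|z|)\kappa+CM\delta+\frac{C\,|\sigma-zm|(S)}{\kappa|S|},$$
and we conclude as in Step 3. ∎

## 5 Upper large deviations

Set
$$G(k)=\sup\Big\{\mathcal E(\rho)+Ah^{1+p/d}:\ (\rho,h)\text{ admissible},\ \frac{\|\rho\|_2^2}{2b}+h\le k\Big\}.$$
Theorem 1.2 will follow from two propositions.

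**Proposition 5.1.** *If $\liminf\big(-v_n^{-1}\log\mathbb P(Z_n\ge x)\big)<k$, then $x\le G(k)$.*

**Proposition 5.2.** *If $x<G(k)$, then $\limsup\big(-v_n^{-1}\log\mathbb P(Z_n\ge x)\big)\le k$.*

By Theorem 1.1, $\mathcal E$ is convex and $\mathcal E(0)=\beta$. For $p\le p^*$, Minkowski's inequality and Lemma 2.1(2) give
$$|\mathcal E(\rho)^{1/p}-\mathcal E(\rho')^{1/p}|\le\|\rho-\rho'\|_{-1}\le C\|\rho-\rho'\|_2.\tag{5.1}$$

### 5.1 Laws of small entropy

Let $s=n^{1/(d+p)}$, which is the size of a bubble. Let $r$ be a number of the form $2^{-i}L$ within a factor $2$ of $s^{1/2-1/(2d)}$. Since $v_n\le s^d$ and $n=s^{d+p}$,
$$r^p\sqrt{nv_n}\,\log n=o(n).\tag{5.2}$$

Let $\mathbb Q_n$ be a law for the $bn$ points, with $\mathcal H(\mathbb Q_n|\mathbb P)=O(v_n)$. Reveal the points one at a time. Let $g$ be the sum of the conditional densities of the $X_i$, given the earlier points. Define $g'$ in the same way for the $Y_i$, with $g'=1$ if $b=1$. Both functions have integral $n$. The chain rule and the convexity of $\operatorname{ent}$ give
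$$\mathbb E_{\mathbb Q_n}[H(g)+H(g')]\le\mathcal H(\mathbb Q_n|\mathbb P).\tag{5.3}$$
Using Marton's inequality, we couple $(\mu,\nu)$, of law $\mathbb Q_n$, with a pair $(\mu_0,\nu_0)$ of law $\mathbb P$. For a dyadic cube $S$ and $B=LS$, write $f_S=(g^B)_r$ and $f'_S=(g'^B)_r$.

**Lemma 5.3.** *There are events of probability tending to $1$ with the following property. Along any sequence of outcomes in these events with $H(g)+H(g')=O(v_n)$, for each dyadic $S$ and $B=LS$:*

1. *$\mu(B)\sim|B|$ and $\mu(B)-g(B)=o(n/L)$.*
2. *$\operatorname{loc}_r(\mu^B)\le C|B|$ for large $n$.*
3. *$H(f_S)\le(1+o(1))\int_B\operatorname{ent}(g)$, and $W(f_S,m_B)=O(n)$.*
4. *$\mathsf d((\mu^B)_r,f_S)=o(n^{1/p})$.*
5. *$\mathsf d_\varepsilon(\mu^B,\mu_0^B)\le3\varepsilon^{-1}\mathsf d(f_S,m_B)+o(n^{1/p})$ for each $\varepsilon$.*

*The same holds for $\nu,\nu_0,g',f'_S$.*

*Proof.* We require three things of the outcomes. First, the measures $\mu_0^B$ and $\nu_0^B$ are typical at scale $r$. Second, the two configurations differ in at most $\sqrt{nv_n}\log n$ points. Third, every dyadic subcube $D$ of $\Lambda$ of side at least $r$ satisfies
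$$|\mu(D)-g(D)|\le C\log n\,\sqrt{1+g(D)},\tag{5.4}$$
and likewise for $\nu$.

The first two requirements hold with probability tending to $1$. For the third, $\mu(D)-g(D)$ is the terminal value of a martingale with predictable variation at most $g(D)\le n$. We apply Freedman's inequality with $v=1,2,4,\dots$ and take a union bound over $v$ and $D$.

Item 1 follows at once. By (5.2), we also have
$$r^p|\mu^B-\mu_0^B|(B)=o(n).\tag{5.5}$$
Item 2 follows from (5.5), (T2) and Lemma 2.2(4). For item 3, let $\bar a=g(B)/|B|$, which tends to $1$. Then $\bar aH(f_S)\le\int_Bg\log(g/\bar a)\le\int_B\operatorname{ent}(g)$. Lemma 2.4 gives the bound $O(n)$.

For item 4, let $\zeta=\mu^B-g^B$. Here the constants may depend on $S$ and on the entropy bound. The two normalizing factors differ by $O(n^{-1/2}\log n)$, and $g(D)\le\sqrt{ng(D)}$. So $|\zeta(D)|$ obeys the bound (5.4) too.

Consider the cubes $D$ of side $t\ge r$. If $p\le2$, concavity gives $\sum_D(1+g(D))^{p/2}\le Cnt^{dp/2-d}$. If $p>2$, the inequality $g\le2+\operatorname{ent}(g)$ gives the same bound with an extra term $Cv_n^{p/2}$. Write $\zeta_r$ as a telescoping sum over the dyadic scales and use Lemma 2.1(1). This gives
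$$n^{-1/p}\|\zeta_r\|_{-1}\le C\log n\sum_{t=r,2r,\dots}\Big(t^{1-d/2}+1_{p>2}\,t^{-(d-1-d/p)}s^{d/2-1-d/p}\Big).$$
Both series are geometric. At $t=r$, the second term is at most $Cs^{-d/(2p)}$. Hence $\|\zeta_r\|_{-1}=o(n^{1/p})$. Item 4 now follows from (1.2), (2.1) and item 3.

For item 5, let $\omega=\mu^B\wedge\mu_0^B$, so that $\omega_r\le2$. Remove $\omega$ from both measures. By (5.5), averaging the two remainders at scale $r$ costs $o(n)$. Lemma 2.2(3), applied with $\omega_r$, gives
$$\mathsf d_\varepsilon(\mu^B,\mu_0^B)\le3\varepsilon^{-1}\mathsf d\big((\mu^B)_r,(\mu_0^B)_r\big)+o(n^{1/p}).$$
We conclude by item 4 and the typicality of $\mu_0^B$. ∎

### 5.2 Proof of Proposition 5.1

Let $\mathbb Q_n=\mathbb P(\,\cdot\mid Z_n\ge x)$. Along a subsequence, its entropy is at most $k_1v_n$ for some $k_1<k$. By (5.3), the event $H(g)+H(g')\le kv_n$ has probability at least $1-k_1/k$.

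We can therefore fix a sequence of outcomes for which this bound holds, $Z_n\ge x$, and the conclusions of Lemma 5.3 hold. We may also assume that $(\mu_0,\nu_0)$ satisfies (3.2) and Lemma 3.3 for all $B=LS$ and $z\in\mathbb Q^d$ such that $S\subset(0,1)^d$ or $z=0$.

Items 2 to 4 of Lemma 5.3 give $W(\mu^B,m_B)=O(n)$, and likewise for $\nu$. Taking $S=Q$ and using Lemma 2.2(2), we get for $\varepsilon\le1/2$
$$x^{1/p}\le\limsup n^{-1/p}\mathsf d_{2\varepsilon}(\mu,\nu)+C_k\varepsilon^{1/p}.\tag{5.6}$$

**Step 1. The limiting objects.** Let $\mathfrak e_n$ be the image under $y\mapsto y/L$ of the measure $v_n^{-1}(\operatorname{ent}(g)+\operatorname{ent}(g'))m_\Lambda$. After extraction, $\mathfrak e_n$ converges weakly to a measure $\mathfrak e$ on $Q$ of mass at most $k$. Let $h$ be the total mass of the atoms of $\mathfrak e$ if $p\ge p^*$, and let $h=0$ otherwise.

Put $a_S=\mu(LS)/|LS|$ and $a'_S=\nu(LS)/|LS|$. By Jensen's inequality and Lemma 5.3(1), both numbers are $1+O(\sqrt{v_n/n})+o(1/L)$. After another extraction, $L(a_S-a'_S)\to\rho_S$ for all $S$. Let $\rho^\delta=\sum_S\rho_S1_S$, the sum running over the dyadic cubes of side $\delta$.

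If $p>p^*$, these functions vanish and we set $\rho=0$. If $p\le p^*$, then $v_n=n/L^2$. Since $\operatorname{ent}(1+u)\sim u^2/2$, Jensen's inequality gives
$$\frac{|S|\rho_S^2}{2b}\le\liminf\mathfrak e_n(S).$$
The $\rho^\delta$ thus form a martingale bounded in $L^2(Q)$, which converges to some $\rho$ of zero mean. Sum the last inequality over the cubes that avoid a given finite set of atoms, and let $\delta\to0$. In all cases, we find that $(\rho,h)$ is admissible and that
$$\frac{\|\rho\|_2^2}{2b}+h\le k.$$
Fix $\sigma\in L^p(Q,\mathbb R^d)$ with $\operatorname{div}\sigma=\rho$. It is enough to prove that $x\le\int\Phi(\sigma)+Ah^{1+p/d}$.

**Step 2. Dividing $Q$ into cubes.** Fix $\varepsilon$, then $\eta>0$, and then a small dyadic $\delta$. From now on, $S$ runs over the cubes of side $\delta$, and $B=LS$. If $p\ge p^*$, call $S$ *special* when it contains an atom of $\mathfrak e$ of mass at least $\eta$. For small $\delta$, the other cubes satisfy $\mathfrak e(S)\le\eta$. If $p<p^*$, no cube is special.

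Enlarge each special $S$ to a cube $S^+$ of side $R_\varepsilon\delta$ that has $S$ in a corner. In each coordinate, extend away from the atom if it lies on a face orthogonal to that coordinate, and in either direction otherwise. For small $\delta$, the cubes $S^+$ lie in $Q$ and have disjoint interiors. Let $U$ be their union, and let $V$ be the union of the special cubes. As $\delta\to0$, we have $|U|\to0$ and $\limsup\mathfrak e(V)\le h$.

Let $\psi$ be the density equal to $f_S$ on $LS$ for each special $S$, to $1$ on $L(U\setminus V)$, and to $0$ elsewhere. Define $\psi'$ in the same way with $f'_S$. By Corollary 2.7, scaling and Lemma 5.3(3),
$$\limsup n^{-1}W(\psi,\psi')\le(1+\varepsilon)A\,\mathfrak e(V)^{1+p/d}.\tag{5.7}$$
For the other cubes, Lemma 2.4 gives
$$\limsup\frac1n\sum_{S\text{ not special}}\big(W(f_S,m_B)+W(f'_S,m_B)\big)\le\Delta,\tag{5.8}$$
where $\Delta=Ck\eta^{p/d}$ if $p\ge p^*$, and $\Delta=Ck^{p/2}\delta^{\min(p,\,d+p-dp/2)}$ if $p<p^*$.

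Choose $z_S\in\mathbb Q^d$ within $\delta$ of the mean of $\sigma$ on $S$, except that $z_S=0$ when $S\subset U$ or $S$ meets $\partial Q$. Then $\sigma^\delta=\sum_Sz_S1_S$ tends to $\sigma$ in $L^p$. Define
$$\hat\mu=\psi+\sum_{S\not\subset U}\mu_0^B,\qquad\tilde\nu=\psi'+\sum_{S\not\subset U}\nu_0^B,\qquad\hat\nu=\psi'+\sum_{S\not\subset U}\nu_0^{B+z_S}.$$
Subadditivity, (3.2) and (5.7) give
$$\limsup n^{-1}W(\hat\mu,\hat\nu)\le\int_Q\Phi(\sigma^\delta)+(1+\varepsilon)A\,\mathfrak e(V)^{1+p/d}.\tag{5.9}$$

**Step 3. Comparison inside each cube.** Set
$$\omega=\sum_S(2\varepsilon+a_S-1)m_B,\qquad\omega'=\sum_S(2\varepsilon+a'_S-1)m_B.$$
For large $n$, both measures are at least $\varepsilon m_\Lambda$. On $B$, moving $\mu+2\varepsilon m$ to $\mu^B+\omega$ costs at most $|a_S-1|\,W(\mu^B,m_B)=o(n)$.

We then move $\mu^B+\omega$ to $\hat\mu+\omega$ on $B$. For $S\not\subset U$, we use item 5 of Lemma 5.3. For $S\subset U$, we use items 2 and 4, and we move $f_S$ to $m_B$ if $S$ is not special. Summing over $S$ and using (5.8), we obtain
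$$\limsup n^{-1}W(\mu+2\varepsilon m_\Lambda,\hat\mu+\omega)\le C\varepsilon^{-p}\Delta+C|U|.\tag{5.10}$$
The same bound holds for $W(\nu+2\varepsilon m_\Lambda,\tilde\nu+\omega')$.

**Step 4. Reconnecting the cubes.** It remains to move $\tilde\nu+\omega'$ to $\hat\nu+\omega$. Their difference is
$$\zeta=\sum_{S\not\subset U}\big(\nu_0^B-\nu_0^{B+z_S}\big)-\sum_S(a_S-a'_S)m_B.$$
Let $t=t(L)$. By Lemma 3.3, $t^p|\zeta|(\Lambda)=o(n)$. By the same lemma, the average at scale $t$ of the first sum is the divergence of a stream within $o(n^{1/p})$ of $\sigma^\delta(\cdot/L)$. The second sum equals $L^{-1}(\rho^\delta(\cdot/L)+o(1))$, and $L^{-1}\rho(\cdot/L)$ is the divergence of $\sigma(\cdot/L)$. Lemma 2.2(1) therefore gives
$$\limsup n^{-1/p}\mathsf d(\tilde\nu+\omega',\hat\nu+\omega)\le\varepsilon^{-1}\big(\|\sigma^\delta-\sigma\|_p+\|\rho^\delta-\rho\|_{-1}\big).\tag{5.11}$$
The right side tends to $0$ with $\delta$.

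**Conclusion.** We have $\mathsf d(\hat\mu+\omega,\hat\nu+\omega)\le\mathsf d(\hat\mu,\hat\nu)$. Insert (5.9), (5.10) and (5.11) into (5.6) by the triangle inequality. Let $\delta\to0$, then $\eta\to0$, and then $\varepsilon\to0$. This gives $x\le\int\Phi(\sigma)+Ah^{1+p/d}$. ∎

### 5.3 Proof of Proposition 5.2

**Step 1. The change of measure.** Choose an admissible pair $(\rho,h)$ with $\|\rho\|_2^2/(2b)+h\le k$ and $\mathcal E(\rho)+Ah^{1+p/d}>x$. By (5.1), we may assume that $\rho$ is constant on the cubes of a dyadic partition and vanishes near $0$. If $h=0$, put $f=f'=1$. Otherwise, the definition of $A$ and a dilation give a bubble of entropy $H(f)+H(f')=h$ with nearly optimal cost. In both cases we can arrange that
$$\mathcal E(\rho)+T(f,f')>x.\tag{5.12}$$
On $\Lambda$, define
$$F(y)=f(y/s)+\frac{\rho(y/L)}{bL},\qquad F'(y)=f'(y/s)-\frac{(b-1)\rho(y/L)}{bL}.$$
Under $\mathbb Q_n$, let the points be independent, with density $F/n$ for the $X_i$ and $F'/n$ for the $Y_i$. Then $g=F$, $g'=F'$, and
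$$\mathcal H(\mathbb Q_n|\mathbb P)=H(F)+H(F')\le(k+o(1))v_n.$$
By (1.3), it is enough to show that $\mathbb Q_n(Z_n\ge x)\to1$.

Suppose that this fails. Let $O$ be the union of the interiors of the cubes of the partition. For each dyadic $S\subset O$ and each $z$, the densities are eventually constant on $LS\cup(LS+z)$. Hence we can choose outcomes, along a subsequence, such that:

- $Z_n<x$, and the conclusions of Lemma 5.3 hold.
- $(\mu,\nu)$ is regular in $O$, with $\ell=L$.
- $Ln^{-1}\int\varphi(\cdot/L)\,d(\mu-\nu)\to\int\varphi\rho$ for all $\varphi$ in a countable dense subset of $C^1(Q)$.

For the last property, the fluctuations are $O(Ln^{-1/2})$. The bubble is present only if $p\ge p^*$, and it contributes $O(s^{d+1}/n)=o(1)$.

**Step 2. The cost of the stream.** Let $\gamma$ be an optimal plan from $\mu$ to $\nu$. After extraction, the $L$-rescalings of $j_\gamma$ and $c_\gamma$ converge weakly on $Q$ to $\sigma$ and $\mathfrak c$. We have $\operatorname{div}\sigma=\rho$ and $\mathfrak c(Q)\le x$. We write $a$ and $s$ as superscripts for the absolutely continuous and singular parts. Since $|O|=1$, Proposition 4.1 gives
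$$x\ge\int_Q\Phi(\sigma^a)+\mathfrak c^s(Q).\tag{5.13}$$

Let $p=1$, so that there is no bubble. We have $|\sigma^s|\le\mathfrak c^s$. The integrable stream $K\rho-\sigma^a$ has the same divergence as $\sigma^s$. A bounded field that annihilates all divergence-free integrable streams in $Q$ is a gradient. So, by the Hahn–Banach theorem, the infimum of $\|j\|_1$ over the integrable streams with this divergence equals
$$\sup\Big\{\int\nabla\varphi\cdot d\sigma^s:\ \varphi\text{ smooth and $1$-Lipschitz}\Big\}\le\mathfrak c^s(Q).$$
As $\Phi(\sigma^a+j)\le\Phi(\sigma^a)+|j|$, (5.13) gives $x\ge\mathcal E(\rho)$. This contradicts (5.12).

Let $p>1$. The rescaling of $\mu$ tends to $m_Q$, and the cost is $O(n)$. By Lemma 2.5, all edges of $\gamma$ have length $o(L)$. Hölder's inequality then gives $\sigma\in L^p(Q)$. By (5.13),
$$x\ge\mathcal E(\rho)+\mathfrak c(\{0\}).$$
To contradict (5.12), it remains to prove that $\mathfrak c(\{0\})\ge T(f,f')$.

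**Step 3. The cost of the bubble.** By (1.1), $W(F,F_r)=O(r^ps^d)=o(n)$. With Lemma 5.3(4), this gives $W(F,\mu_r)=o(n)$. Likewise $W(\nu_r,F')=o(n)$. Compose plans along the chain
$$F\to\mu_r\to\mu\to\nu\to\nu_r\to F'.$$
For the first and last arrows we use optimal plans, whose edges have length $o(L)$ by Lemma 2.5. For the second and fourth we use the plans that define $\operatorname{loc}_r$. For the middle arrow we use $\gamma$. The resulting plan $\bar\gamma$ has edges of length $o(L)$.

Let $u$ be a small negative power of $2$, such that $\rho=0$ on $[0,8u]^d$. For a closed set $E\subset[0,4u]^d$, Minkowski's inequality and Lemma 5.3(2) give
$$\limsup\Big(\frac1n\int_{y\in LE}|y'-y|^p\,d\bar\gamma(y,y')\Big)^{1/p}\le\mathfrak c(E)^{1/p}+Cu^{d/p}.$$
By scaling, $T_{4uL}(F,F')\ge nT(f,f')$. Lemma 2.6 thus yields
$$T(f,f')^{1/p}\le\mathfrak c([0,4u]^d)^{1/p}+C\,\mathfrak c\big([0,4u]^d\setminus\{0\}\big)^{1/p}+Cu^{d/p}.$$
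Letting $u\to0$ gives the required bound. ∎

### 5.4 Proof of Theorem 1.2

The number $G(k)$ is the supremum of $\mathcal E(\sqrt k\,\rho)+A(kh)^{1+p/d}$ over the admissible pairs with $\|\rho\|_2^2/(2b)+h\le1$. By (5.1) and Corollary 2.7, $G$ is finite and continuous, with $G(0)=\beta$. It is non-decreasing. It tends to infinity, because $\mathcal E(\rho)\ge\|\rho\|_{-1}^p$ and $A>0$.

If $p\ge p^*$, then $G$ is strictly increasing, since we can increase $h$. If $p<p^*$, then $u\mapsto G(u^2)$ is convex, so $G$ is strictly increasing where it exceeds $\beta$. Thus, for $x>\beta$, the number $J(x)$ is the unique solution $k>0$ of $G(k)=x$. This gives the stated properties of $J$. The limit follows from Propositions 5.1 and 5.2.

For $p>p^*$, we have $G(k)=\beta+Ak^{1+p/d}$. For $p=2$, we have $\mathcal E(\rho)=\beta+\|\rho\|_{-1}^2$. The first non-zero Neumann eigenvalue of $Q$ is $\pi^2$, so $G(k)=\beta+2bk/\pi^2$. ∎

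## 6 Lower large deviations

*Proof of Theorem 1.3.*

**Step 1. Existence and convexity.** Let $u_n(x)=-n^{-1}\log\mathbb P(Z_n\le x)$. Fix $N$ and set $\ell=N^{1/d}$. Place $(\lfloor L/\ell\rfloor-1)^d$ cubes of side $\ell$ in a corner of $\Lambda$. The rest of $\Lambda$ has an integer volume, which is $o(n)$. It is a connected union of boxes with sides in $[\ell,2\ell]$.

This rest can be divided into cells of volume $1$ and diameter at most $C\ell$. To see this, go through a spanning tree of the boxes, starting from the leaves. Let each box give to its parent a piece of itself, of volume less than $1$, so as to be left with an integer volume. Then cut each resulting set into cells.

Let $w_i$ be the volumes of the cubes and cells. One sample puts exactly $w_i$ points in each of them with probability
$$\frac{n!}{n^n}\prod_i\frac{w_i^{w_i}}{w_i!}\ge\prod_i\frac1{e\sqrt{w_i}}.$$
Condition on this event for each sample. The costs in the cubes are then independent copies of $NZ_N$, and the cells cost $o(n)$ in total. For $\vartheta\in(0,1)$ and $x>\vartheta x_1+(1-\vartheta)x_2$, subadditivity gives
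$$\limsup_nu_n(x)\le\vartheta u_N(x_1)+(1-\vartheta)u_N(x_2)+\frac{b\log(e\sqrt N)}N.\tag{6.1}$$

Let $I(x)=\lim_{x'\downarrow x}\limsup_nu_n(x')$. By (6.1), $I$ is convex, and taking $x_1=x_2$ shows that $I(x)\le\liminf_nu_n(x)$. If $x_1>\beta_{\min}$, then $u_N(x_1)<\infty$ for some $N$, because $Z_N$ is continuous in the points. Hence $I$ is finite, and therefore continuous, on $(\beta_{\min},\infty)$. Since $\limsup_nu_n(x)\le I(x')$ for all $x'<x$, the limit exists and equals $I(x)$. Theorem 1.1 gives $I(x)=0$ for $x\ge\beta$.

**Step 2. Positivity.** Let $0<x<x'<\beta$. Replace the samples by independent Poisson processes of intensity $1$. There are events $\mathcal G_\ell$, determined by the points in $[0,\ell]^d$ and of probability tending to $1$, along which the configurations are regular in $(0,1)^d$.

For large $\ell$, the following holds on $\mathcal G_\ell$: every optimal plan whose marginals agree with $\mu,\nu$ on $(0,\ell)^d$ satisfies $c_\gamma((0,\ell)^d)\ge x'\ell^d$. Otherwise Proposition 4.1 would produce a measure of mass at most $x'$ with density at least $\beta$ on $(0,1)^d$.

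Fix such an $\ell$ with $\mathbb P(\mathcal G_\ell)>x/x'$, and place $\lfloor L/\ell\rfloor^d$ disjoint cubes of side $\ell$ in $\Lambda$. If the optimal cost in $\Lambda$ is at most $xn$, the translate of $\mathcal G_\ell$ occurs in at most $xn/(x'\ell^d)$ of these cubes. By Hoeffding's inequality, this has probability at most $e^{-cn}$, where $c>0$ depends on $x$. Conditioning each process to have $n$ points in $\Lambda$ multiplies the bound by at most $(e\sqrt n)^b$. Thus $I(x)>0$.

**Step 3. The inequality $\beta_{\min}<\beta$.** For $b=2$, we have $\beta_{\min}=0$. We also have $\beta>0$, because a positive fraction of the $X_i$ have no $Y_j$ within distance $1$.

Let $b=1$. Suppose that two sample points are within distance $\delta$ of each other, and at distance at least $2$ from $\partial\Lambda$. Take one of them as the origin. An optimal plan sends them to a measure $\omega\le m$ of mass $2$. In particular $M=\int|y|^{p-1}d\omega\ge c$. Moving both points to the origin increases the cost by at most $C\delta M$.

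For some basis vector $e_i$, the function $\chi(y)=|y|^{p-2}y\cdot e_i$ satisfies $\int|\chi|\,d\omega\ge M/d$. Split $\omega$ at a median of $\chi$ into two measures $\omega^\pm$ of mass $1$, and let $a^\pm=\int\chi\,d\omega^\pm$. The median lies between $a^-$ and $a^+$, so $\int|\chi|\,d\omega\le3(|a^+|+|a^-|)$. For $\eta\in(0,1)$, place the two points at $\eta\operatorname{sign}(a^\pm)e_i$ and send them to $\omega^\pm$. For $|u|\le1$,
$$|y-ue_i|^p\le|y|^p-pu\chi(y)+Cu^2\big(|y|^{-1}+|y|^{p-1}\big).$$
Since $\int|y|^{-1}d\omega\le C\le CM$, the cost has decreased by at least $(c\eta-C\eta^2-C\delta)M$. For suitable constants $\eta$ and $\delta$, this is bounded below by a positive constant.

With probability tending to $1$, the sample contains $cn$ disjoint pairs of this kind. Modifying all of them lowers $Z_n$ by a positive constant. Hence $\beta_{\min}<\beta$. ∎
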